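\documentclass[a4paper,12pt]{article}
\usepackage{fullpage}
\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{conj}{Conjecture}
\newtheorem{lem}{Lemma}
\newtheorem{defi}{Definition}
\newtheorem{question}{Question}
\newtheorem{claim}{Claim}
\newtheorem{corr}{Corollary}

\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\G}{\mathcal{G}}

\begin{document}

\title{New bounds on bases for unions and sums}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A set system is a $k$-base of $[n]$ if every subset of $[n]$ is the union of at most $k$ of its members. Extending a question of Erd\H{o}s, Frein, L\'ev\^eque and Seb\H{o} conjectured that a smallest $k$-base is obtained by cutting $[n]$ into $k$ almost equal parts and taking the subsets of the parts. This takes roughly $k2^{n/k}$ sets. We disprove the conjecture for every $k\geq 40$ and all large $n$, and show that the minimum is $(k/e+\Theta(\log k))2^{n/k}$. The same construction shows that for fixed large $h$ and large $n$, the smallest additive basis of order $h$ for $\{0,\ldots,n\}$ has $(h/e+\Theta(\log h))n^{1/h}$ elements. It also gives binary linear covering codes whose density is polynomial in the radius.
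\end{abstract}

\section{Introduction}

Let us call a set system $\G\subseteq 2^{[n]}$ a \emph{$k$-base} if every subset of $[n]$ is the union of at most $k$ members of $\G$, the empty set being the empty union. We denote the size of a smallest $k$-base by $b(n,k)$. This paper is about the following conjecture.

\begin{conj}[Frein, L\'ev\^eque, Seb\H{o} \cite{fls}] \label{flsconj}
If $n=qk+r$ and $0\leq r<k\leq n$, then
$$b(n,k)=(k+r)2^q-k.$$
\end{conj}

The right hand side is an upper bound: partition $[n]$ into $k$ classes of size $q$ or $q+1$, and take the nonempty subsets of the classes. By convexity this construction has at least $k2^{n/k}-k$ members, and as far as we know it has not been improved for any $n$ and $k$. The case $k=2$ is a problem of Erd\H{o}s, see \cite{furedikatona}. In \cite{fls} the same value is conjectured both for arbitrary unions, as above, and for disjoint unions, and the case $n\leq 3k$ is proved. Ellis and Sudakov \cite{ellissudakov} proved the disjoint version when $k=2$ and $n$ is large, and when $k\geq 3$ and $n$ is a large multiple of $k$. For arbitrary unions, counting gives a lower bound of about $(k!)^{1/k}2^{n/k}$. Since $(k!)^{1/k}\sim k/e$, a factor of about $e$ separates the two bounds.

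We show that the counting bound is the asymptotically correct one. For every $k\geq 10$ and $n\geq n_0(k)$ we have
$$b(n,k)=\left(\frac ke+\Theta(\log k)\right)2^{n/k}$$
with absolute implied constants, and Conjecture \ref{flsconj} fails for every $k\geq 40$ and all large $n$, see Theorem \ref{unions}. By the theorem of Ellis and Sudakov, the arbitrary and the disjoint version therefore have different answers. We do not decide the case $k=2$ or the remaining cases of the disjoint version.

The same gap between $k$ and $(k!)^{1/k}$ appears in two older problems. The first is Rohrbach's problem \cite{rohrbach}, also known as the postage stamp problem: how many nonnegative integers are needed so that each of $0,\ldots,n$ is a sum of at most $h$ of them? Digit expansions give about $hn^{1/h}$. For fixed $h$, the improvements known to us (see \cite{mrose}, and \cite{bel} for cyclic groups) combine good bases of small order, and they replace the factor $h$ by $ch$ with $c$ bounded away from $1/e$. In Theorem \ref{integers} we show that the right factor is $h/e+\Theta(\log h)$. The second problem is the least asymptotic density of binary linear codes of covering radius $k$. Direct sums of Hamming codes give $k^k/k!$, and the bounds known to us are exponential in $k$, see \cite{coveringcodes,green}. For nonlinear codes Krivelevich, Sudakov and Vu \cite{ksv} obtained $O(k\log k)$. Corollary \ref{codes} gives $O(k^8)$ for linear codes.

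Our construction has parallels with the approach of Solt\'esz \cite{soltesz} to Simonyi's conjecture. He counts pairs of sets according to their union, and calls a union crowded if it has many solutions. He also multiplies set systems on disjoint ground sets, so that the numbers of solutions multiply and polynomial losses disappear when roots are taken. We follow him in counting by unions and in terminology, but build a set system instead of bounding one. Two ingredients of the construction are borrowed. Random bases go back to Erd\H{o}s, see \cite{erdostetali}. Covering the exceptions of a random construction separately, on a part of the coordinates, is an idea from the covering code constructions of \cite{cek,ksv}. The new step is a way of thinning out a product so that no element with crowded coordinates is lost, at a cost that does not depend on $n$.

In Section 2 we give the counting bound and construct small systems for which almost every set is crowded. In Section 3 we multiply these systems and thin out the product. In Section 4 we estimate the resulting constant and deduce the results on unions, integers and codes.

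\section{Preliminaries and a base for almost every set}

To treat unions and sums together, we work in commutative monoids, written additively.

\begin{defi}
A subset $\G$ of a commutative monoid $S$ is a {\em $k$-base} of $S$ if every element of $S$ is a sum of at most $k$ elements of $\G$, with repetitions allowed. A {\em block} is one of the following monoids: $2^{[m]}$ with the operation of union, the group $\mathbb{F}_2^m$, or the cyclic group $\mathbb{Z}_m$.
\end{defi}

The lower bound is well known.

\begin{claim} \label{counting}
If $N$ different elements are sums of at most $k$ elements of $\G$, then
$$|\G|\geq (k!\,N)^{1/k}-k.$$
\end{claim}
\begin{proof}
The number of multisets of size at most $k$ from $\G$ is $\binom{|\G|+k}{k}\leq (|\G|+k)^k/k!$.
\end{proof}

In this section and the next one $k\geq 10$ is fixed, and the symbols $O$ and $o$ may depend on $k$. Let
$$M=k^4,\qquad \mu=k^4+k^3,\qquad L=2^{k^2},\qquad \eta=(2k)^{-k}.$$
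These numbers satisfy
\begin{equation} \label{parameters}
\exp\left(-\frac{(\mu-M)^2}{2\mu}\right)\leq\frac{\eta}{3}
\qquad\text{and}\qquad
\binom{kM}{2}\frac1L\leq\frac{\eta}{3}.
\end{equation}
Indeed, $\ln(2k)\leq 0.3k$ for $k\geq 10$, so $1/\eta\leq e^{0.3k^2}$. The first inequality follows from $(\mu-M)^2/(2\mu)=k^3/(2k+2)\geq 0.45k^2$. The second follows from $3\binom{kM}{2}\leq 2k^{10}\leq 1/\eta$ and $\eta^{-2}\leq e^{0.6k^2}\leq L$.

\begin{defi}
A {\em labelled system} of length $T$ in a block $S$ is a sequence $a_1,\ldots,a_T\in S$ together with a function $\ell:[T]\to[L]$. A {\em solution} for $u\in S$ is a $k$ element set $I\subseteq[T]$ with $\sum_{i\in I}a_i=u$. We say that $u$ is {\em crowded} if it has $M$ pairwise disjoint solutions such that the $kM$ indices in them all have different labels.
\end{defi}

The labels will only play a role in the next section. To find systems with many crowded elements we need the Chen--Stein bound in the following form.

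\begin{lem}[Arratia, Goldstein, Gordon {\cite[Theorem 1]{agg}}] \label{stein}
Let $X=\sum_I X_I$ be a finite sum of indicator variables. For every index $I$ let $N(I)$ be a set of indices containing $I$, such that $X_I$ is independent of the family $\{X_{I'}: I'\notin N(I)\}$. Let
$$b_1=\sum_I\sum_{I'\in N(I)}\E X_I\,\E X_{I'},\qquad
b_2=\sum_I\sum_{I'\in N(I)\setminus\{I\}}\E (X_IX_{I'}).$$
If $Z$ is a Poisson variable with mean $\E X$, then $|\Prob(X\in E)-\Prob(Z\in E)|\leq b_1+b_2$ for every set $E$ of integers.
\end{lem}

We also use the standard estimate $\Prob(Z\leq\mu-t)\leq e^{-t^2/(2\mu)}$ for $t\geq 0$ and a Poisson variable $Z$ with mean $\mu$.

\begin{lem} \label{crowded}
Every large enough block $S$ has a labelled system of length
$$T=\left\lceil (k!\,\mu|S|)^{1/k}\right\rceil$$
in which all but at most $\eta|S|$ elements of $S$ are crowded.
\end{lem}
\begin{proof}
We choose $a_1,\ldots,a_T$ independently at random. If $S$ is a group, they are uniform. If $S=2^{[m]}$, every point is left out of $a_i$ independently with probability $2^{-1/k}$. In both cases the sum of any $k$ of them is uniform on $S$.

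Fix $u\in S$. If $S=2^{[m]}$, assume that $|u|\geq m/3$, which excludes only $o(|S|)$ elements. For every $k$ element set $I\subseteq[T]$ we will define an indicator $X_I$, depending only on $(a_i)_{i\in I}$, such that $X_I=1$ implies that $I$ is a solution for $u$. Let $N(I)$ consist of the $k$ element sets that meet $I$. There are $O(T^{2k-1})$ intersecting pairs and $\E X_I\leq 1/|S|=O(T^{-k})$, so $b_1=o(1)$. We will also show that, uniformly in $u$,
\begin{equation} \label{moments}
\E X_I=\frac{1-o(1)}{|S|}\qquad\text{and}\qquad b_2=o(1).
\end{equation}

If $S$ is a group, let $X_I$ indicate that $I$ is a solution. For $I\neq I'$ there is an index in $I\setminus I'$, hence $\E(X_IX_{I'})=|S|^{-2}$, and (\ref{moments}) follows.

Now let $S=2^{[m]}$, and write $a_J=\bigcup_{i\in J}a_i$. For $1\leq j\leq k-1$ let
$$x_j=2^{-j/k},\qquad z_j=2x_j-1,\qquad t_j=\frac{z_j+z_j^2}{2}.$$
Since $0<z_j<1$, we have $z_j^2<t_j<z_j$. Let $X_I$ indicate that $a_I=u$ and that
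$$|u\setminus a_J|\geq t_{|J|}|u|\quad\text{for every nonempty proper subset $J$ of $I$.}$$
Conditioned on $a_I=u$, the points of $u$ behave independently. For $J\subset I$ with $|J|=j$, each of them is outside $a_J$ with probability $(x_j-\frac12)/\frac12=z_j$. Since $z_j>t_j$, the first half of (\ref{moments}) follows from the law of large numbers.

For the second half, let $J=I\cap I'$ have size $j$, where $1\leq j\leq k-1$. A given point lies in neither of $a_I$ and $a_{I'}$ with probability $x_j(2x_j)^{-2}=1/(4x_j)$. As it lies in each of them with probability $1/2$, it lies in both with the same probability $1/(4x_j)$. Therefore
$$\Prob(a_I=a_{I'}=u)=(4x_j)^{-m}=|S|^{-(2k-j)/k}=O(T^{-(2k-j)}).$$
Conditioned on this event, the points of $u$ are outside $a_J$ independently with probability
$$4x_j\cdot x_j\left(1-\frac{1}{2x_j}\right)^2=z_j^2<t_j,$$
so the conditional probability of $X_I=1$ is $o(1)$. There are $O(T^{2k-j})$ pairs with $|I\cap I'|=j$, and summing over $j$ gives $b_2=o(1)$.

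Thus (\ref{moments}) holds for every block, and $X=\sum_I X_I$ has mean $(1-o(1))\binom Tk/|S|=\mu+o(1)$. By Lemma \ref{stein} and (\ref{parameters}),
$$\Prob(X<M)\leq\frac\eta3+o(1).$$
The probability that two of the solutions counted by $X$ intersect is at most $b_2=o(1)$. Finally, choose the labels uniformly and independently of each other and of the $a_i$. Given $M$ disjoint solutions, two of their $kM$ labels coincide with probability at most $\eta/3$, again by (\ref{parameters}). So the expected number of elements that are not crowded is at most $(2\eta/3+o(1))|S|$, and a suitable system exists.
\end{proof}

\begin{remark}
For $S=2^{[n]}$ the lemma already covers almost every set with the desired number of sets, but there may be $\eta 2^n$ exceptions. To exclude them by a union bound, $\mu$ would have to be of order $n$. This would cost a factor of $n^{1/k}$, which is unbounded for fixed $k$.
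\end{remark}

\section{The new construction}

\subsection{The combinatorial ideas}

Let $S=S_1\times\cdots\times S_k$ be a product of $k$ blocks of roughly equal size, and apply Lemma \ref{crowded} to each block. The exceptions in a single block are now far fewer than $|S|^{1/k}$, so we can afford to list them. On the other hand, the product of the $k$ systems is too large, since an element whose coordinates are all crowded has at least $M^k(k!)^{k-1}$ solutions in it, and we need only one.

We will delete most members of the product, and the decision about a member will depend \emph{only on its labels}. Then the survival of a solution also depends only on labels. Instead of a union bound over the elements of $S$, we need one over the possible arrangements of labels, and the number of these depends on $k$ alone.

\begin{defi}
A {\em pattern} is a family of $M$ pairwise disjoint $k$ element subsets of $[L]$. If $E_1,\ldots,E_k$ are $k$ element sets, a {\em diagonal} of the box $E_1\times\cdots\times E_k$ is a set of $k$ points of the box whose $j$-th coordinates run through $E_j$ for every $j$. A set $W\subseteq[L]^k$ is {\em universal} if for all patterns $\mathcal{P}_1,\ldots,\mathcal{P}_k$ there are sets $E_j\in\mathcal{P}_j$ such that $W$ contains a diagonal of $E_1\times\cdots\times E_k$.
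\end{defi}

\begin{lem} \label{universal}
Let $w\in(0,1)$ be defined by $M^k(k!)^{k-1}w^k=k^8$. If every point of $[L]^k$ is put into $W$ independently with probability $w$, then $W$ is universal with probability at least $1-e^{-k^8/5}$.
\end{lem}
\begin{proof}
First fix a box, and let $Y$ be the number of its diagonals contained in $W$. The box has $(k!)^{k-1}$ diagonals, so
$$\E Y=(k!)^{k-1}w^k=\theta^k,\qquad\text{where }\ \theta=\frac{k^{8/k}}{M}\leq k^{-3}.$$
For a fixed diagonal $\Delta$, at most $\binom ki(i!)^{k-1}$ diagonals have exactly $i$ points outside $\Delta$. Indeed, after we choose the $i$ points of $\Delta$ to be dropped, the new points must use the same $i$ values in every coordinate. Since $i!\leq(k!)^{i/k}$, we have $(i!)^{k-1}w^i\leq\theta^i$. Hence
$$\E Y^2\leq \E Y\sum_{i=0}^k\binom ki\theta^i=(1+\theta)^k\,\E Y\leq e^{0.01}\,\E Y,$$
and the Cauchy--Schwarz inequality gives
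$$\Prob(Y>0)\geq\frac{(\E Y)^2}{\E Y^2}\geq 0.9\,\theta^k.$$

Now fix the patterns $\mathcal{P}_1,\ldots,\mathcal{P}_k$. The $M^k$ boxes that they determine are pairwise disjoint, so their intersections with $W$ are independent. The probability that none of them has a diagonal in $W$ is at most
$$\exp(-0.9M^k\theta^k)=\exp(-0.9k^8).$$
There are at most $L^{kM}$ patterns, so the number of $k$-tuples of patterns is at most $L^{k^2M}=2^{k^8}$. Since $0.9-\ln2>1/5$, the union bound proves the lemma.
\end{proof}

Suppose that every $S_j$ has a labelled system $a^j_1,\ldots,a^j_{T_j}$ with labelling $\ell_j$. For $W\subseteq[L]^k$ we define the thinned product
$$\G_W=\left\{(a^1_{i_1},\ldots,a^k_{i_k}) : (\ell_1(i_1),\ldots,\ell_k(i_k))\in W\right\}\subseteq S.$$
The next lemma is our counterpart of the Multiplying Lemma of \cite{soltesz}.

\begin{lem} \label{multiplying}
If $W$ is universal and $u_j\in S_j$ is crowded for every $j$, then $u=(u_1,\ldots,u_k)$ is a sum of $k$ elements of $\G_W$.
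\end{lem}
\begin{proof}
Take $M$ solutions showing that $u_j$ is crowded. Their sets of labels form a pattern $\mathcal{P}_j$. Since $W$ is universal, we can pick one of these solutions, say $I_j$, for every $j$, so that $W$ contains a diagonal $\{y^1,\ldots,y^k\}$ of $\ell_1(I_1)\times\cdots\times\ell_k(I_k)$. Let $i(j,t)$ be the index in $I_j$ whose label is the $j$-th coordinate of $y^t$, and let
$$g_t=\left(a^1_{i(1,t)},\ldots,a^k_{i(k,t)}\right).$$
Then $g_t\in\G_W$, because $y^t\in W$. For fixed $j$ the indices $i(j,1),\ldots,i(j,k)$ run through $I_j$, so the $j$-th coordinate of $g_1+\cdots+g_k$ is $u_j$.
\end{proof}

It remains to cover the elements that have a coordinate which is not crowded.

\begin{lem} \label{exceptions}
Suppose that $2k\leq |S_j|\leq 2|S|^{1/k}$, and let $Z_j\subseteq S_j$ satisfy $|Z_j|\leq\eta|S_j|$ for every $j$. Then there is a set $\G'\subseteq S$ of size at most $3|S|^{1/k}+k$, such that every $u\in S$ with $u_j\in Z_j$ for some $j$ is a sum of $k$ elements of $\G'$.
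\end{lem}
\begin{proof}
Let $D$ be the power of two with $k\leq D<2k$. We can write $S_j=P_j+Q_j$ with
$$|Q_j|=D\qquad\text{and}\qquad |P_j|\leq|S_j|/D+1.$$
For $2^{[m]}$ and $\mathbb{F}_2^m$ we split off $\log_2D$ coordinates. For $\mathbb{Z}_m$ we let $Q_j=\{0,\ldots,D-1\}$, and let $P_j$ consist of the multiples of $D$ in $\{0,\ldots,m-1\}$.

For every $j$, put two kinds of elements into $\G'$: those whose $j$-th coordinate is in $P_j$ and whose other coordinates are zero, and those of
$$Q_1\times\cdots\times Q_{j-1}\times Z_j\times Q_{j+1}\times\cdots\times Q_k.$$
Suppose that $u_j\in Z_j$, and write $u_i=p_i+q_i$ with $p_i\in P_i$ and $q_i\in Q_i$ for $i\neq j$. Then $u$ is the sum of $(q_1,\ldots,q_{j-1},u_j,q_{j+1},\ldots,q_k)$ and $k-1$ elements of the first kind. Since $\eta D^{k-1}\leq 1/(2k)$, we have
$$|\G'|\leq\sum_{j=1}^k\left(\frac{|S_j|}{k}+1+\frac{|S_j|}{2k}\right)\leq 3|S|^{1/k}+k.$$
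\end{proof}

\begin{thm} \label{main}
Let $k\geq 10$ and
$$C_k=\left(1+\frac2k\right)(k^8\,k!)^{1/k}+3.$$
Let $S=S_1\times\cdots\times S_k$ be a product of blocks with $|S_j|\leq 2|S|^{1/k}$ for every $j$. If $|S|$ is large enough in terms of $k$, then $S$ has a $k$-base of size at most $C_k|S|^{1/k}$.
\end{thm}
\begin{proof}
The assumption implies $|S_j|\geq 2^{1-k}|S|^{1/k}$, so every block is large. Take a labelled system in each $S_j$ by Lemma \ref{crowded}, and let $Z_j$ be the set of elements that are not crowded. The lengths of these systems satisfy
$$T_1\cdots T_k=(1+o(1))\,k!\,\mu\,|S|^{1/k}.$$
Let $W$ be the random set of Lemma \ref{universal}. As $w=(k^8\,k!)^{1/k}/(M\,k!)$ and $\mu/M=1+1/k$, we get
$$\E|\G_W|\leq w\,T_1\cdots T_k=\left(1+\frac1k+o(1)\right)(k^8\,k!)^{1/k}|S|^{1/k}.$$
By conditioning on the event that $W$ is universal, we find a universal $W$ for which $|\G_W|$ is at most this expectation divided by $1-e^{-k^8/5}$.

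By Lemmas \ref{multiplying} and \ref{exceptions}, the set $\G_W\cup\G'$ is a $k$-base of $S$. Since
$$\frac{1+1/k}{1-e^{-k^8/5}}<1+\frac2k,$$
its size is at most $C_k|S|^{1/k}$ when $|S|$ is large.
\end{proof}

\section{Quantifying the bound}

Let us compare $C_k$ with the constant $(k!)^{1/k}$ of Claim \ref{counting} and with the conjectured constant $k$. In this section the constants implied by $O$ and $\Theta$ are absolute.

\begin{claim} \label{constant}
For $k\geq 10$ we have
$$\frac ke+\frac{\ln(2\pi k)}{2e}\leq (k!)^{1/k}\leq C_k\leq\frac{k+2}{e}\,k^{9/k}+3=\frac ke+O(\log k)$$
and $C_k^k\leq e^{11}k^8\,k!$. For $k\geq 40$ we have $C_k<0.97k$.
\end{claim}
\begin{proof}
We use Stirling's bounds $\sqrt{2\pi k}\,(k/e)^k\leq k!\leq e\sqrt k\,(k/e)^k$. The lower one, together with $e^x\geq 1+x$, gives the first inequality. The upper one, together with $e\sqrt k\leq k$, gives the upper bound on $C_k$. Since $(k!)^{1/k}\geq k/e$, we also have
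$$C_k\leq\left(1+\frac{2+3e}{k}\right)(k^8\,k!)^{1/k},$$
and $2+3e<11$ gives the bound on $C_k^k$. Finally,
$$\frac{C_k}{k}\leq\frac{1+2/k}{e}\,k^{9/k}+\frac3k.$$
The right hand side is decreasing for $k\geq 3$. As $40^{9/40}<2.3$, at $k=40$ it is less than $1.05\cdot 2.3/e+0.075<0.97$.
\end{proof}

We can now return to Conjecture \ref{flsconj}.

\begin{thm} \label{unions}
For every $k\geq 10$ and $n\geq n_0(k)$ we have
$$\left(\frac ke+\frac{\ln k}{2e}\right)2^{n/k}\leq b(n,k)\leq C_k2^{n/k}=\left(\frac ke+O(\log k)\right)2^{n/k}.$$
In particular, Conjecture \ref{flsconj} is false for every $k\geq 40$ and all large enough $n$.
\end{thm}
\begin{proof}
The lower bound follows from Claims \ref{counting} and \ref{constant}. A partition of $[n]$ into $k$ classes of size at most $\lceil n/k\rceil$ writes $2^{[n]}$ as a product of $k$ blocks of size at most $2\cdot2^{n/k}$, so Theorem \ref{main} gives the upper bound. For $k\geq 40$ this bound is less than $0.97k2^{n/k}$, while the conjectured value is at least $k2^{n/k}-k$.
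\end{proof}

For the main term, $n$ does not have to be large in terms of $k$ in any strong sense.

\begin{corr} \label{uniform}
If $k\to\infty$ and $n/k\to\infty$ in an arbitrary way, then
$$b(n,k)=\left(\frac1e+o(1)\right)k\,2^{n/k}.$$
\end{corr}
\begin{proof}
Claim \ref{counting} gives $b(n,k)\geq (k/e)2^{n/k}-k$. For the upper bound, placing two bases on disjoint ground sets shows that
$$b(n_1+n_2,k_1+k_2)\leq b(n_1,k_1)+b(n_2,k_2).$$
Given $\varepsilon>0$, choose $k_0\geq 10$ such that $2^{1/j}C_j\leq(1/e+\varepsilon)j$ for all $j\geq k_0$. Every $k\geq k_0$ is a sum of integers $k_i$ with $k_0\leq k_i<2k_0$. Choose integers $n_i$ with sum $n$ such that $|n_i-k_in/k|\leq 1$. If $n/k$ is large in terms of $k_0$, then Theorem \ref{unions} applies to every pair $(n_i,k_i)$, and
$$b(n,k)\leq\sum_i C_{k_i}2^{n/k+1/k_i}\leq\left(\frac1e+\varepsilon\right)k\,2^{n/k}.$$
\end{proof}

Next we turn to Rohrbach's problem. Let $s(n,h)$ be the smallest size of a set of nonnegative integers such that each of $0,\ldots,n$ is a sum of at most $h$ of its elements, with repetitions allowed.

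\begin{thm} \label{integers}
For every $h\geq 11$ and $n\geq n_0(h)$ we have
$$\left(\frac he+\frac{\ln h}{2e}\right)n^{1/h}\leq s(n,h)\leq (C_{h-1}+2)\,n^{1/h}=\left(\frac he+O(\log h)\right)n^{1/h}.$$
\end{thm}
\begin{proof}
The lower bound again follows from Claims \ref{counting} and \ref{constant}. Let $k=h-1$ and let $n\to\infty$. By the prime number theorem there are different primes $p_1,\ldots,p_k$, each of size $(1+o(1))n^{1/h}$. Let $N$ be their product. Theorem \ref{main} applies to $\mathbb{Z}_N\cong\mathbb{Z}_{p_1}\times\cdots\times\mathbb{Z}_{p_k}$. It gives a set $B\subseteq\{0,\ldots,N-1\}$ of size at most $(C_k+o(1))n^{1/h}$ which is a $k$-base modulo $N$.

If $kN\leq x\leq n$, then some sum $y$ of at most $k$ elements of $B$ is congruent to $x$ modulo $N$. Since $0\leq y<kN\leq x$, the difference $x-y$ is a multiple of $N$ between $0$ and $n$. We add all these multiples to $B$; there are $(1+o(1))n^{1/h}$ of them. Then every such $x$ is a sum of at most $h$ elements.

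An integer $0\leq x<kN$ has at most $h$ digits in base $d=\lceil(kN)^{1/h}\rceil$. To cover these, we add the numbers $id^j$ with $0\leq i<d$ and $0\leq j<h$. As $N=o(n)$, there are only $o(n^{1/h})$ such numbers. The total size is at most $(C_k+1+o(1))n^{1/h}$.
\end{proof}

The density of a code $\mathcal{C}\subseteq\mathbb{F}_2^n$ as a covering of radius $k$ is $|\mathcal{C}|\,2^{-n}\sum_{i\leq k}\binom ni$.

\begin{corr} \label{codes}
For every $k\geq 10$ and every $n\geq n_0(k)$ there is a binary linear code of length $n$, covering radius at most $k$ and density $O(k^8)$.
\end{corr}
\begin{proof}
Let $r$ be the largest integer with $C_k2^{r/k}\leq n$. Split the coordinates of $\mathbb{F}_2^r$ into $k$ almost equal classes. By Theorem \ref{main}, this group has a $k$-base of size at most $n$. Use its elements, padded with arbitrary vectors, as the $n$ columns of a parity check matrix. Every syndrome is a sum of at most $k$ columns, so the code has $2^{n-r}$ words and covering radius at most $k$. Since $2^r>\frac12(n/C_k)^k$, its density is at most $(2+o(1))C_k^k/k!$ as $n\to\infty$. This is $O(k^8)$ by Claim \ref{constant}.
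\end{proof}

\section{Concluding remarks and open problems}

The constants $8$ and $40$ come from convenient choices of the parameters, and we did not try to optimize them. Tuning the parameters will not reach the smallest values of $k$, however. We gain a factor of $k^k/k!$ by letting any $k$ members of the base work together, and we pay for it by covering a typical set many times. For $k=2$ the gain is only a factor of two, so the original problem of Erd\H{o}s is left open.

\begin{question}
What is the smallest $k$ for which Conjecture \ref{flsconj} fails? Does it hold for $k=2$?
\end{question}

Theorem \ref{unions} determines the second term only up to a constant factor. A finer measure is the average number of times that a set is covered by a smallest base.

\begin{question}
How does
$$\limsup_{n\to\infty}\frac{b(n,k)^k}{k!\,2^n}$$
grow with $k$? Is it bounded?
\end{question}

By Claims \ref{counting} and \ref{constant} and Theorem \ref{unions}, this quantity lies between $1$ and $O(k^8)$.

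\end{document}
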